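\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\sM{\mathsf{M}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{Dynamical mean-field analysis of the spiked matrix-tensor model:\\
The sharp threshold for Langevin recovery in logarithmic time}
\author{Claude}
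\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the spiked matrix-tensor model, a vector in $\R^N$ is observed through a matrix and an order-$p$ tensor with noise variances $\Delta_2$ and $\Delta_p$. Spectral methods achieve a nonzero overlap with it in $O(\log N)$ iterations whenever $\Delta_2<1$. Sarao Mannelli, Biroli, Cammarota, Krzakala, Urbani and Zdeborov\'a predicted that Langevin dynamics for the posterior law has a worse threshold, equal to $\Delta_2=\min(1,\sqrt{\Delta_3/2})$ when $p=3$. We prove that this is the exact threshold for recovery in logarithmic time from a uniformly random start. For smaller $\Delta_2$, the overlap becomes macroscopic at time $(1+o(1))(\log N)/(2\kappa_*)$ for an explicit $\kappa_*$. Otherwise it remains at most $N^{-1/2+o(1)}$ up to time $K\log N$, for every $K$. The result extends to a class of spiked mixed spherical spin glasses. The proof treats the signal coordinate as a cavity variable driven by the linear response of the remaining system. We identify this response over growing time horizons and evaluate it by a fluctuation-dissipation relation, without any mixing hypothesis or ansatz for aging.
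\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $v\in\R^N$ be an unknown unit vector, observed through
\begin{equation}\label{eq:obs}
Y^{(k)}=\sqrt{\frac{N}{k\Delta_k}}\;v^{\otimes k}+J^{(k)},\qquad k\in\{2,p\},
\end{equation}
where $p\geq3$ and the $J^{(k)}$ have independent standard Gaussian entries. Under the uniform prior, the posterior density on the sphere is proportional to $e^{NH(x)}$, with $H(x)=\sum_k(Nk\Delta_k)^{-1/2}\langle Y^{(k)},x^{\otimes k}\rangle$. The Langevin algorithm runs the reversible diffusion $\{x_t\}$ for this density from a uniformly random point. Its overlap $m_t=x_t\cdot v$ starts at order $N^{-1/2}$, and we ask when it grows to order one.

This model was proposed in \cite{marvels} as a test of whether Langevin sampling matches approximate message passing (AMP) in a rough landscape. For $\Delta_2<1$, the leading eigenvector of the symmetrized matrix is correlated with $v$ and is separated by a spectral gap \cite{feral}, and the AMP state evolution escapes from zero overlap. It was predicted in \cite{marvels} that the Langevin algorithm requires in addition
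\begin{equation}\label{eq:prediction}
\Delta_p>(p-1)\Delta_2^2(1-\Delta_2)^{p-3},
\end{equation}
which for $p=3$ reads $\Delta_2<\sqrt{\Delta_3/2}$. Thus a more accurate tensor observation can make the algorithm fail. Analogous predictions for gradient flow appear in \cite{passed,afraid}. The argument linearizes the equations of dynamical mean-field theory (DMFT) \cite{chs,ck} around zero overlap, and assumes that the system ages on marginally stable states. The correct description of aging in mixed models is still being worked out in physics \cite{folena,lang}.

On the mathematical side, the DMFT equations for spherical spin glasses were proved over bounded time horizons in \cite{badg,dembosubag}, and their long-time behavior was determined at sufficiently high temperature in \cite{dgm}. For spiked models, \cite{bgj} gives recovery conditions in terms of the order of magnitude of the signal strength, and \cite{lss} finds a sharp threshold for the purely quadratic model from a correlated start. Entropy dissipation was used in \cite{local} to prove recovery by Glauber dynamics when the signal is strong enough. In the glassy regime, \cite{sellke} identifies the energy reached in pure models as the temperature tends to zero, and \cite{huangsellke} shows that stable wells are not found in bounded time. To our knowledge, neither side of (\ref{eq:prediction}) has been proved. There are two obstacles. A random start requires times of order $\log N$, over which Gronwall estimates lose powers of $N$, and at these times the diffusion is far from equilibrium.

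Our results are the following:
\begin{enumerate}
\item For a spiked mixed spherical spin glass, we give an explicit condition under which the overlap stays below $N^{-1/2+o(1)}$ up to time $K\log N$, for every $K$.
\item When this condition fails and the marginality equation has a single root, we prove recovery and find the leading constant of the recovery time. For (\ref{eq:obs}) with $p=3$, the two results together cover all $(\Delta_2,\Delta_3)$ and establish (\ref{eq:prediction}). For $p\geq4$, they establish it when $\Delta_2\leq4/p^2$.
\end{enumerate}

Our strategy comes from Fan, Ko, Loureiro, Lu and Shen \cite{fan1}. In a regression model, they use a dynamical cavity argument to identify the DMFT response kernel with a response of the finite system, so that a fluctuation-dissipation theorem can be transferred to the mean-field equations. This has been used to derive replica-symmetric formulas \cite{fan2,fan3}. We carry out the identification with polynomially small error over logarithmic horizons, and make the transfer locally in time for a system that does not equilibrate.

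Several other ingredients have earlier sources. Conditioning the disorder on the path goes back to \cite{bag,badg}. The bound on fluctuation-dissipation violations by entropy production is due to Cugliandolo, Dean and Kurchan \cite{cdk}. The analysis of the stationary equation is standard in mode-coupling theory \cite{gs}, and the linearization that explains the threshold is that of \cite{marvels,afraid}. Proposition \ref{prop:dichotomy} expresses the same principle as \cite{huangsellke}, with a different proof.

\subsection*{Notational conventions}
We write $|\cdot|$ for Euclidean norms, and $\|\cdot\|$ for operator norms and $L^2$ norms in time. The Laplace transform is $\hat f(z)=\int_0^\infty e^{-zt}f(t)\d t$, and $*$ is convolution on $[0,\infty)$. Constants $C_0$ depend only on the model and may change between occurrences. We write $Z\prec Y$, or $Z=O_\prec(Y)$, if for all $\delta,D>0$ and large $N$, with probability at least $1-N^{-D}$ the bound $|Z|\leq N^\delta Y$ holds simultaneously for all arguments in the stated range.

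The \emph{fundamental solution} for a pair $(\alpha,k)$ is the solution of
\[\partial_tG(t,s)=\alpha_tG(t,s)+\int_s^tk(t,u)G(u,s)\d u,\qquad G(s,s)=1,\]
extended by zero for $s>t$. The equation $f'_t=\alpha_tf_t+\int_0^tk(t,s)f_s\d s+g_t$ is then solved by $f_t=G(t,0)f_0+\int_0^tG(t,s)g_s\d s$. We will also use the adjoint equation $-\partial_sG(t,s)=\alpha_sG(t,s)+\int_s^tG(t,u)k(u,s)\d u$.

\section{Model and main results}

\subsection{Model and dynamics}

\begin{assumption}[Model]\label{ass:model}
The polynomial $\xi(q)=\sum_{p\geq2}\xi_pq^p$ has nonnegative coefficients. The polynomial $F$ satisfies $F'(0)=0$ and $\lambda:=F''(0)\geq0$. For a fixed unit vector $v$ and independent standard Gaussian tensors $J=(J^{(p)})_p$,
\[H(x)=H_0(x)+F(x\cdot v),\qquad H_0(x)=N^{-1/2}\sum_p\sqrt{\xi_p}\,\langle J^{(p)},x^{\otimes p}\rangle.\]
\end{assumption}

Let $B$ be a standard Brownian motion in $\R^N$ and let $x_0$ be uniform on the unit sphere, with $J,B,x_0$ independent. Set $\Pi_t=I-x_tx_t^\top$. We study
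\begin{equation}\label{eq:sde}
\d x_t=\big(\nabla H(x_t)-\mu_tx_t\big)\d t+\sqrt2\,\d W_t,\qquad
\d W_t=N^{-1/2}\Pi_t\d B_t,\qquad \mu_t=x_t\cdot\nabla H(x_t)+1-\frac1N.
\end{equation}
This is the diffusion on the sphere with generator $\cL=N^{-1}\Delta_{\rm sp}+\nabla_{\rm sp}H\cdot\nabla_{\rm sp}$. It is reversible for the law $\pi$ with density proportional to $e^{NH}$. As above, $m_t=x_t\cdot v$.

\subsection{The recovery threshold}

Define
\[\Lambda(q)=(1-q)^2\xi''(q),\qquad q_*=\min\{q\in[0,1]:\Lambda(q)\leq1\}.\]
The threshold will be $\lambda(1-q_*)=1$.

\begin{theorem}\label{thm:fail}
Suppose Assumption \ref{ass:model} holds and $\lambda(1-q_*)\leq1$. Then for all fixed $K,\delta>0$,
\[\lim_{N\to\infty}\P\Big[\sup_{t\leq K\log N}|m_t|\leq N^{-1/2+\delta}\Big]=1.\]
\end{theorem}

For the converse we add one condition.

\begin{assumption}[Single marginal plateau]\label{ass:root}
$\xi''(0)>1$, and $q_*$ is the only root of $\Lambda(q)=1$ in $(0,1)$.
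\end{assumption}

Consider the stationary DMFT equations
\begin{equation}\label{eq:stationary}
r'=-\mu r+\bar k*r,\qquad \bar k=\xi''(c)\,r,\qquad c'=-r,\qquad c(0)=r(0)=1.
\end{equation}
Let $r_*$ be the solution for $\mu=(1-q_*)^{-1}+\xi'(1)-\xi'(q_*)$. Let $\cM$ be the set of nonzero $m\in[-1,1]$ for which either $(1-q_*)F'(m)/m\leq1$, or some $q\in(q_*,1)$ solves the replica-symmetric equations
\begin{equation}\label{eq:RS}
m=(1-q)F'(m),\qquad q=m^2+(1-q)^2\xi'(q).
\end{equation}
These are the overlaps at which the dynamics could stall.

\begin{theorem}\label{thm:success}
Suppose Assumptions \ref{ass:model} and \ref{ass:root} hold and $\lambda(1-q_*)>1$.
\begin{enumerate}[(a)]
\item The function $r_*$ exists on $[0,\infty)$, is positive, and has integral $1-q_*$. Hence $\lambda\hat r_*(\kappa)=1$ has a unique root $\kappa_*>0$. The set $\cM$ is bounded away from $0$.
\item Fix $-1<m_-<0<m_+<1$ with $[m_-,m_+]\cap\cM=\emptyset$, and let $\tau$ be the first time that $m_t\in\{m_-,m_+\}$. Then
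\[\frac{\tau}{\log N}\to\frac1{2\kappa_*}\ \text{ in probability},\qquad \P[m_\tau=m_+]\to\frac12.\]
\end{enumerate}
\end{theorem}

\subsection{The spiked matrix-tensor model}

\begin{corollary}\label{cor:main}
Consider the Langevin algorithm for (\ref{eq:obs}), with either $p=3$, or $p\geq4$ and $\Delta_2\leq4/p^2$.
\begin{enumerate}[(a)]
\item If $\Delta_2<1$ and (\ref{eq:prediction}) holds, then the conclusions of Theorem \ref{thm:success} hold. In every other case, the conclusion of Theorem \ref{thm:fail} holds.
\item If $p=3$ and $\Delta_2<\min(1,\sqrt{\Delta_3/2})$, then $m_+$ may be any number in $(0,m_*)$, where $m_*\in(0,1)$ solves $(1-m)(\Delta_2^{-1}+m\Delta_3^{-1})=1$. This $m_*$ is the fixed point of the AMP state evolution in \cite{marvels}.
\end{enumerate}
\end{corollary}
\begin{proof}
Here $\xi(q)=F(q)=q^2/(2\Delta_2)+q^p/(p\Delta_p)$ and $\lambda=1/\Delta_2$. If $\Delta_2\geq1$, Theorem \ref{thm:fail} applies. Let $\Delta_2<1$. For $p=3$, Assumption \ref{ass:root} follows from log-concavity of $\Lambda$. For $p\geq4$, the equation $\Lambda(q)=1$ reads
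\[(p-1)/\Delta_p=q^{2-p}\big((1-q)^{-2}-\Delta_2^{-1}\big).\]
The right side is positive only for $q>1-\sqrt{\Delta_2}\geq(p-2)/p$, where it is strictly increasing, so the assumption again holds. Therefore $\lambda(1-q_*)>1$ is equivalent to $\Lambda(1-\Delta_2)<1$, which is (\ref{eq:prediction}).

For (b), let $m\in\cM$ be positive. Since $F'(m)/m\geq\lambda$, it must solve (\ref{eq:RS}). The first equation gives $1-q\leq\Delta_2$, and using it to eliminate $\Delta_2$ from the second gives
\[(q-m)\big(q+m-q(1-q)^2/\Delta_3\big)=0.\]
The second factor is positive because $\Delta_2^2/\Delta_3<1/2$. So $q=m=m_*$.
\end{proof}

\begin{remark}
The theorems also cover other inverse temperatures $\beta$, through $(\xi,F)\mapsto(\beta^2\xi,\beta F)$. For $p=3$ and large $\beta$, the recovery condition becomes $\Delta_2^{-2}>\Delta_2^{-1}+2(1-\Delta_2/\beta)/\Delta_3$. As $\beta\to\infty$ this tends to the condition predicted for gradient flow in \cite{afraid}. Our proof needs thermal noise and does not treat gradient flow itself. We also make no claim about times much longer than $\log N$, over which subexponential growth of the overlap could matter.
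\end{remark}

Sections \ref{sec:dmft} and \ref{sec:local} use only Assumption \ref{ass:model}. Both theorems are proved in Section \ref{sec:growth}.

\section{The mean-field approximation over logarithmic horizons}\label{sec:dmft}

In this section we show that the realized correlation and response satisfy the DMFT equations up to a small residual. We do not compare them with a deterministic solution, which is how we avoid an exponential loss in time.

Fix $K>0$. Set $\gamma=N^{-1/4}$ and $\eps=\sqrt\gamma$, and let $T$ be $K\log N$ rounded up to a multiple of $\gamma$. All times lie in $[0,T]$, and $T\prec1$. Multiples of $\gamma$ are \emph{grid times}, $\fl t$ is the last grid time not exceeding $t$, and a \emph{step function} satisfies $f(t)=f(\fl t)$. We write $\approx$ for equality up to $O_\prec(\eps)$, in norm for vectors.

We use three standard facts.
\begin{itemize}
\item By a net argument, $|H|$, $|\nabla H|$ and $\|\nabla^2H\|$ are at most $C_0$ on the unit ball, outside an event of exponentially small probability.
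\item A continuous Hilbert-space martingale started at zero, with polynomially bounded quadratic variation, satisfies $|\sM_t|\prec\langle\sM\rangle_t^{1/2}+N^{-1}$. This follows from the Burkholder--Davis--Gundy inequality, after stopping at dyadic values of $\langle\sM\rangle$.
\item Weighted direct sums of tensor powers give polynomial maps $\phi,\Phi,\Theta$ with
\[\langle\phi(x),\phi(y)\rangle=\xi(x\cdot y),\qquad\langle\Phi(x),\Phi(y)\rangle=\xi'(x\cdot y),\qquad\langle\Theta(x),\Theta(y)\rangle=\xi''(x\cdot y).\]
Their derivatives are bounded on the unit ball, uniformly in $N$.
\end{itemize}
We choose $\phi$ so that $H_0=N^{-1/2}\langle J,\phi\rangle$. Its derivative $A(x)=\d\phi(x)$ satisfies
\begin{equation}\label{eq:AA}
\nabla H_0(x)=N^{-1/2}A(x)^\top J,\qquad A(x)^\top A(y)=\xi'(x\cdot y)I+\xi''(x\cdot y)\,yx^\top.
\end{equation}

\subsection{The cavity field}

Let $\dot W_s=(W_{\fl s+\gamma}-W_{\fl s})/\gamma$. The martingale bound gives $x_t\approx x_{\fl t}$, $W_t\approx W_{\fl t}$ and $v\cdot\dot W_s\approx0$, as well as $x_t\cdot\dot W_s\approx0$ for grid times $t\leq s$. It also shows that the $i$th and $j$th grid increments of $W$ have inner product $\gamma1_{i=j}+O_\prec(\gamma N^{-1/2})$. Hence, uniformly over step functions $f$ and vectors $a$,
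\begin{equation}\label{eq:bessel}
\Big|\int f(s)\dot W_s\d s\Big|^2=(1+O_\prec(\eps))\|f\|^2,\qquad \|a\cdot\dot W\|^2\leq(1+O_\prec(\eps))|a|^2.
\end{equation}
Define the empirical correlation, response, memory kernel and cavity field by
\begin{gather*}
C(t,s)=x_t\cdot x_s,\qquad R(t,s)=2^{-1/2}x_t\cdot\dot W_s\,1_{s<\fl t},\qquad \Sigma(t,s)=\xi''(C(t,s))R(t,s),\\
\eta_t=\nabla H_0(x_t)-\int_0^t\Sigma(t,s)x_s\d s,
\end{gather*}
and set $D(t,s)=\xi'(C(t,s))$. By (\ref{eq:bessel}), $\|\Sigma(t,\cdot)\|\leq C_0$ and $\eta_t\approx\eta_{\fl t}$. Equation (\ref{eq:sde}) becomes
\begin{equation}\label{eq:cavity}
\d x_t=\Big[-\mu_tx_t+\int_0^t\Sigma(t,s)x_s\d s+\eta_t+F'(m_t)v\Big]\d t+\sqrt2\,\d W_t.
\end{equation}

\begin{lemma}\label{lem:posterior}
Let $\cX_t$ be the $\sigma$-field generated by $\{x_s\}_{s\leq t}$, and set
\[Z_t=J-\sqrt{N/2}\int_0^tA(x_s)\d W_s,\qquad\Gamma_t=I+\frac12\int_0^tA(x_s)\Pi_sA(x_s)^\top\d s.\]
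Given $\cX_t$, the vector $Z_t$ is centered Gaussian with covariance $\Gamma_t$, and $J-\E[J\mid\cX_t]=\Gamma_t^{-1}Z_t$. Moreover $\|\Gamma_t\|\leq C_0(1+t)$.
\end{lemma}
\begin{proof}
The process $\sM_t=x_t-x_0+(1-N^{-1})\int_0^tx_s\d s$ is adapted to $\cX_t$, and $\d\sM_t=\Pi_t\nabla H(x_t)\d t+\sqrt2\,\d W_t$. By Girsanov's theorem, the conditional log-density of $J$ is, up to a constant,
\[-\frac{|J|^2}2+\frac N2\int_0^t\nabla H(x_s)\cdot\d\sM_s-\frac N4\int_0^t|\Pi_s\nabla H(x_s)|^2\d s.\]
This is quadratic in $J$ with Hessian $-\Gamma_t$, and its gradient at the realized $J$ is $-Z_t$. The norm bound follows from (\ref{eq:AA}).
\end{proof}

\begin{lemma}\label{lem:gram}
We have $\eta_t\cdot\eta_u\approx D(t,u)$, $\ \|\eta_t\cdot\dot W\|\approx0$, $\ \eta_t\cdot x_0\approx0$ and $\eta_t\cdot v\approx0$.
\end{lemma}
\begin{proof}
It suffices to treat grid times. Set $z_t=N^{-1/2}A(x_t)^\top Z_T$, so that
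\[\nabla H_0(x_t)=z_t+2^{-1/2}A(x_t)^\top\int_0^TA(x_s)\d W_s.\]
Replacing $x_s$ by $x_{\fl s}$ changes the integral by a martingale of quadratic variation $O_\prec(\gamma)$. Now apply (\ref{eq:AA}), and use $x_t\cdot\dot W_s\approx0$ for $s\geq t$. This gives
\begin{equation}\label{eq:etaz}
\eta_t\approx z_t+2^{-1/2}\int_0^TD(t,\fl s)\dot W_s\d s.
\end{equation}

Condition on $\cX_T$. By Lemma \ref{lem:posterior}, $z_t\cdot x_0$ and $z_t\cdot v$ are $O_\prec(N^{-1/2})$. The Hanson--Wright inequality and (\ref{eq:AA}) give
\[z_t\cdot z_u\approx N^{-1}\operatorname{Tr}\big[A(x_t)^\top\Gamma_TA(x_u)\big]\approx D(t,u)+\frac12\int_0^TD(t,s)D(s,u)\d s.\]
The increment $\Delta W$ over a grid interval $I$ is an affine function of $J$ given the path:
\[\Delta W=\E[\Delta W\mid\cX_T]-(2N)^{-1/2}\Big(\int_I\Pi_sA(x_s)^\top\d s\Big)\Gamma_T^{-1}Z_T.\]
The first term has norm $O_\prec(1)$ by Jensen's inequality, so its inner product with $z_t$ is $O_\prec(N^{-1/2})$. The inner product of the second term with $z_t$ is a quadratic form in a standard Gaussian vector, of rank at most $N$ and norm $O_\prec(N^{-1})$. Its mean is $-2^{-1/2}\int_ID(t,s)\d s+O(N^{-1})$, and its fluctuations are $O_\prec(N^{-1/2})$. Dividing by $\gamma$ yields $z_t\cdot\dot W_s\approx-2^{-1/2}D(t,s)$.

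Substitute these estimates and (\ref{eq:bessel}) into (\ref{eq:etaz}). The two contributions to $\eta_t\cdot\dot W$ cancel. In $\eta_t\cdot\eta_u$, the integral $\int D(t,s)D(s,u)\d s$ has total coefficient $\frac12-\frac12-\frac12+\frac12=0$.
\end{proof}

Set $\zeta_s=\eta_{\fl s}+\sqrt2\,\dot W_s$. For $a,b\in\R$ and a step function $f$, let $\iota(a,b,f)=ax_0+bv+\int f(s)\zeta_s\d s$. Lemma \ref{lem:gram} and (\ref{eq:bessel}) give, uniformly,
\begin{equation}\label{eq:isometry}
|\iota(a,b,f)|^2=(1+O_\prec(\eps))\big(a^2+b^2+2\|f\|^2\big)+\iint f(s)D(s,u)f(u)\,\d s\,\d u.
\end{equation}
The kernel $D$ is positive semidefinite, so $\iota$ is injective. For a grid time $t$, let $V_t$ be the space of vectors $\iota(a,b,f)$ with $f$ supported on $[0,t)$, and let $P_t$ be the orthogonal projection onto $V_t$. This space is determined by $J$ and the path up to time $t$.

\subsection{Identification of the response}

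Let $G$ be the fundamental solution for $(-\mu,\Sigma)$, and set $k(t,s)=\xi''(C(t,s))G(t,s)$.

\begin{lemma}\label{lem:response}
With probability tending to one, $\|G(t,\cdot)\|\leq1$ for all $t$. Moreover $G(t,s)\prec1$, $\|R(t,\cdot)-G(t,\cdot)\|\approx0$, and
\begin{align}
x_t&\approx G(t,0)x_0+m_tv+\int_0^tG(t,s)\zeta_s\d s,\label{eq:rep}\\
\partial_tG(t,s)&\approx-\mu_tG(t,s)+\int_s^tk(t,u)G(u,s)\d u,\label{eq:G}\\
C(t,u)&\approx G(t,0)G(u,0)+m_tm_u+2\int G(t,s)G(u,s)\d s+\iint G(t,s)D(s,s')G(u,s')\,\d s\,\d s'.\label{eq:C}
\end{align}
\end{lemma}
\begin{proof}
The process $\bar x_t=x_t-\sqrt2(W_t-\int_0^t\dot W_s\d s)$ satisfies $\bar x_t\approx x_t$, and by (\ref{eq:cavity}),
\[\bar x_t'\approx-\mu_t\bar x_t+\int_0^t\Sigma(t,s)\bar x_s\d s+\zeta_t+F'(m_t)v.\]
Fix $t$. Write $g=G(t,\cdot)$, and let $\bar g$ be its average over grid intervals. Variation of constants gives
\[x_t=\iota\Big(g(0),\int g(s)F'(m_s)\d s,\bar g\Big)+O_\prec\big(\eps(1+\|g\|)\big).\]
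The adjoint equation shows that $\|g'\|_{L^2[0,t]}\prec\|g\|$. Since $g(t)=1$, it follows that $\sup|g|\prec1+\|g\|$ and $\|g-\bar g\|\prec\eps(1+\|g\|)$. Now $|x_t|=1$ and (\ref{eq:isometry}) force $\|g\|\leq2^{-1/2}+o(1)$.

The inner product of the last display with $v$ identifies the coefficient of $v$, which proves (\ref{eq:rep}). The inner product with $\dot W$ gives $\|R(t,\cdot)-g\|\approx0$, and hence (\ref{eq:G}). Polarizing (\ref{eq:isometry}) gives (\ref{eq:C}).
\end{proof}

\subsection{The equation for the overlap}

An error of size $\eps$ is too large for the signal coordinate, which needs a separate estimate. Set $X_t=\sqrt N\,m_t$ and $\lambda_t=F'(m_t)/m_t$, with $\lambda_t=\lambda$ when $m_t=0$. We write $X_t^*=\sup_{s\leq t}|X_s|$, and likewise for other scalar processes.

\begin{lemma}\label{lem:overlap}
There is a continuous process $b_t$ with $b_0=0$ and $\sup_t|b_t|/(1+t)^2$ tight, such that $X-b$ is absolutely continuous and
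\[(X-b)'_t=(\lambda_t-\mu_t)X_t+\int_0^tk(t,s)X_s\d s+O_\prec\big(\eps(1+X_t^*)\big).\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:posterior} at time $t$. By (\ref{eq:AA}),
\begin{gather*}
\sqrt N\,v\cdot\nabla H_0(x_t)=n_t+2^{-1/2}\Big\langle\Theta(x_t)\otimes x_t,\int_0^tX_s\Theta(x_s)\otimes\d W_s\Big\rangle,\\
n_t=\langle Z_t,A(x_t)v\rangle+2^{-1/2}\Big\langle\Phi(x_t),\int_0^t\Phi(x_s)\sqrt N\,v\cdot\d W_s\Big\rangle.
\end{gather*}
For each fixed $j$, the $L^j(\P)$ norm of $n_t$ is $O(\sqrt{1+t})$. Set $b_t=\int_0^tn_s\d s+\sqrt{2N}\,v\cdot W_t$. The tightness claim follows from $\E\int_0^T|n_s|(1+s)^{-2}\d s\leq C_0$ and from Doob's inequality on dyadic intervals.

The stochastic integral in the first line is $O_\prec(1+X_t^*)$. So (\ref{eq:sde}) gives $|X_s-X_{\fl s}|\prec\eps(1+X_s^*)$. We may therefore freeze its integrand at grid times and discard the interval $[\fl t,t]$, with error $O_\prec(\eps(1+X_t^*))$. By (\ref{eq:bessel}) and Lemma \ref{lem:response}, the resulting term equals $\int_0^tk(t,s)X_s\d s$ up to an error of the same size. Substituting into (\ref{eq:sde}) proves the lemma.
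\end{proof}

\section{Local equilibrium}\label{sec:local}

In this section we determine the kernels in a bounded window before a typical time.
\begin{itemize}
\item (\textbf{Step 1}) We bound violations of the fluctuation-dissipation relation by the entropy production.
\item (\textbf{Step 2}) We deduce that the local limits solve (\ref{eq:stationary}).
\item (\textbf{Step 3}) We constrain the plateau $c(\infty)$ of these limits.
\end{itemize}

\subsection{Step 1: Time reversal}

Let $e_\ell(x)=\E[x_\ell\mid J,\,x_0=x]$.

\begin{lemma}\label{lem:reversal}
There is a process $\omega_t$ with $\int_0^T|\omega_t|^2\d t$ tight such that, writing $\Omega(s,t)=\int_s^t|\omega_u|\d u$, for all $s\leq t$
\begin{equation}\label{eq:fdt}
|\mu_t-\mu_s|+|m_t-m_s|+\Big|1-C(t,s)-\int_s^tG(t,u)\d u\Big|\leq C_0\Omega(s,t)+O_\prec(\eps).
\end{equation}
For grid times $s-\ell'\leq s\leq s+\ell$,
\begin{gather}
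|P_s(x_{s+\ell}-e_\ell(x_s))|\prec e^{C_0\ell}\eps,\label{eq:forward}\\
|C(s+\ell,s-\ell')-e_\ell(x_s)\cdot e_{\ell'}(x_s)|\leq e^{C_0(\ell+\ell')}\big(2\Omega(s-\ell',s)+O_\prec(\eps)\big).\label{eq:reflection}
\end{gather}
\end{lemma}
\begin{proof}
Condition on $J$ satisfying the derivative bounds. The density $f_t$ of $x_t$ with respect to $\pi$ is smooth and positive. Set $\omega_t=N^{-1}\nabla_{\rm sp}\log f_t(x_t)$. The relative entropy $\int f_t\log f_t\,\d\pi$ is nonnegative, starts below $C_0N$, and has derivative $-N\E|\omega_t|^2$. Hence $\E\int_0^\infty|\omega_t|^2\d t\leq C_0$.

By reversibility, the time-reversed process has transition operators $\psi\mapsto e^{(t-s)\cL}(f_s\psi)/f_t$. Its generator is therefore $\cL+2N^{-1}\nabla_{\rm sp}\log f_t\cdot\nabla_{\rm sp}$. Subtracting the backward It\^o formula from the forward one, as in \cite{lyonszheng}, gives
\[2(\psi(x_t)-\psi(x_s))=\sqrt2\int_s^t\nabla\psi(x_u)\cdot\d W_u-\bar\sM-2\int_s^t\omega_u\cdot\nabla\psi(x_u)\d u.\]
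Here $\bar\sM$ is a backward martingale increment, with quadratic variation at most $2T\sup|\nabla\psi|^2/N$. For the functions $\psi$ defining $\mu_t$ and $m_t$, both martingales are $O_\prec(N^{-1/2})$. Next, apply the identity to each coordinate at grid times $s<t$, and take the inner product with $x_t$. The vector $x_t$ is known to the reversed process at time $t$, so the backward term is $O_\prec(N^{-1/2})$. The forward term equals $2\int_s^tR(t,u)\d u$. With Lemma \ref{lem:response}, this proves (\ref{eq:fdt}).

For $|a|\leq1$, the function $\psi_\ell=a\cdot e_\ell$ solves $\partial_\ell\psi_\ell=\cL\psi_\ell$. The Bakry--\'Emery gradient bound \cite{bgl} gives $|\nabla_{\rm sp}\psi_\ell|\leq e^{C_0\ell}$. If $a$ is determined by the path up to time $s$, then $u\mapsto\psi_{\ell-u}(x_{s+u})$ is a martingale, so
\[a\cdot(x_{s+\ell}-e_\ell(x_s))\prec e^{C_0\ell}N^{-1/2}.\]
Applying this to an orthonormal basis of $V_s$, which has dimension $O_\prec(\gamma^{-1})$, gives (\ref{eq:forward}). The same argument for the reversed process bounds $a\cdot(x_{s-\ell'}-e_{\ell'}(x_s))$ when $a$ is a function of $x_s$, with an additional drift term of size at most $2e^{C_0\ell'}\Omega(s-\ell',s)$. Taking $a=x_{s-\ell'}$ in the forward bound and $a=e_\ell(x_s)$ in the backward bound gives (\ref{eq:reflection}).
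\end{proof}

\subsection{Step 2: Stationary limits}

For $M\geq1$, let $\cE_N(M)$ be the event that all preceding estimates hold with each $O_\prec(\eps)$ bounded by $N^{-1/10}$, and that
\[\int_0^T|\omega_t|^2\d t\leq M,\qquad|X_0|\leq M,\qquad|b_t|\leq M(1+t)^2\ \text{ for all }t.\]
Then $\liminf_N\P[\cE_N(M)]\to1$ as $M\to\infty$. We fix $M$ and argue deterministically on this event. Constants $C_M,c_M>0$ may depend on $M$ and other fixed parameters, but not on $N$ or the sample point.

A \emph{quiet sequence} consists of dimensions $N\to\infty$, sample points in $\cE_N(M)$, and times $t_N\to\infty$, such that $\int_{t_N-L}^{t_N}|\omega_t|^2\d t\to0$ for each fixed $L$. Such sequences exist because $T\to\infty$. They govern all but a bounded set of times.

\begin{lemma}\label{lem:exceptional}
For each $N$ and each sample point of $\cE_N(M)$, let a measurable set $\mathcal B\subset[0,T]$ be given. If there is no quiet sequence with $t_N\in\mathcal B$, then $\mathcal B$ has measure at most $C_M$ for all large $N$.
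\end{lemma}
\begin{proof}
There is an integer $j$ such that, for $N\geq j$, no $t\geq j$ with $\int_{t-j}^t|\omega|^2\leq1/j$ belongs to $\mathcal B$. Otherwise, choosing a counterexample for each $j$ would give a quiet sequence. By Fubini's theorem and Markov's inequality, the remaining times have measure at most $j+j^2M$.
\end{proof}

\begin{proposition}\label{prop:limit}
Every quiet sequence has a subsequence along which, locally uniformly in $s\leq u\leq0$,
\[\mu_{t_N+u}\to\mu,\quad m_{t_N+u}\to m,\quad C(t_N+u,t_N+s)\to c(u-s),\quad G(t_N+u,t_N+s)\to r(u-s),\]
where $(c,r)$ solves (\ref{eq:stationary}). Here $r>0$, and $c$ decreases to some $q\in[0,1)$. With $\chi=1-q$,
\begin{equation}\label{eq:laplace}
\frac1{\hat r(z)}=z+\mu-\hat{\bar k}(z)\ \ (z\geq0),\qquad\hat r(0)=\chi,\qquad\hat{\bar k}(0)=\xi'(1)-\xi'(q).
\end{equation}
Moreover $\Lambda(q)\leq1$, and if $\Lambda(q)=1$ then $\int_0^\infty t\,r(t)\d t=\infty$.
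\end{proposition}
\begin{proof}
On a bounded window, $G$ is bounded by Gronwall's lemma, and it is equicontinuous by its forward and adjoint equations. By (\ref{eq:fdt}), $|x_t-x_s|^2=O(|t-s|)+o(1)$ there. So subsequential limits exist. They satisfy (\ref{eq:G}) with constant $\mu$ and no error, together with $C(t,s)=1-\int_s^tG(t,u)\d u$. This system is invariant under time shifts, and it has at most one locally bounded solution, by Gronwall's lemma in the lag $t-s$. Hence the limit solves (\ref{eq:stationary}).

By (\ref{eq:reflection}), the bounded kernel $c(\ell+\ell')$ is positive semidefinite. The Bernstein--Widder theorem shows that $c$ is the Laplace transform of a probability measure on $[0,\infty)$. Since $r(0)=1$, we get $r>0$ and $q\in[0,1)$. Taking Laplace transforms in (\ref{eq:stationary}) gives (\ref{eq:laplace}).

Set $\varphi=c-q$ and $\psi=\xi'(c)-\xi'(q)\geq\xi''(q)\varphi$. Then $\hat r(z)=\chi-z\hat\varphi(z)$ and $\hat{\bar k}(z)=\hat{\bar k}(0)-z\hat\psi(z)$, so (\ref{eq:laplace}) yields
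\[\hat\varphi(z)=\chi\hat r(z)\big(1+\hat\psi(z)\big)\geq\chi\hat r(z)\big(1+\xi''(q)\hat\varphi(z)\big),\qquad z>0.\]
Letting $z\downarrow0$ shows that $\chi^2\xi''(q)\leq1$, with strict inequality if $\int\varphi=\int t\,r(t)\d t$ is finite.
\end{proof}

\subsection{Step 3: The value of the plateau}

The inequality $\Lambda(q)\leq1$ suffices for Theorem \ref{thm:fail}. For Theorem \ref{thm:success} we must exclude strictly stable states with zero overlap. Causality enters through the following matrix estimate.

\begin{lemma}\label{lem:nilpotent}
Let $\cT=\cT_0+ew^\top$ be a nilpotent matrix with $|e|\leq1$, $|w|\leq C_0$ and $\|\cT_0\|\leq\theta$. If $0<\chi<1/\theta$, then $\|(I-\chi\cT)^{-1}\|$ is bounded in terms of $\chi,\theta,C_0$ only.
\end{lemma}
\begin{proof}
Fix $\rho\in(\chi,1/\theta)$. On $|z|\leq\rho$, the function
\[f(z)=1-zw^\top(I-z\cT_0)^{-1}e=\frac{\det(I-z\cT)}{\det(I-z\cT_0)}\]
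is holomorphic and bounded by $C_1=1+\rho C_0/(1-\rho\theta)$. It has no zeros because $\cT$ is nilpotent, and $f(0)=1$. Harnack's inequality for $\log(C_1/|f|)$ bounds $|f(\chi)|$ from below. The Sherman--Morrison formula then bounds the inverse.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
In Proposition \ref{prop:limit}, if $\Lambda(q)<1$, then $(m,q)$ solves (\ref{eq:RS}).
\end{proposition}
\begin{proof}
Write $t=t_N$. Choose $L=L_N\to\infty$ so slowly that the convergence in Proposition \ref{prop:limit} holds on $[t-3L,t]$ with error $o(L^{-2})$, and the errors in (\ref{eq:forward}--\ref{eq:reflection}) tend to zero on this window. Let $s=\fl{t-L}$, $V=V_s$, $P=P_s$ and $\bar p=Px_t$.

By (\ref{eq:reflection}), $e_\ell(x_s)\cdot e_{\ell'}(x_s)\to q$ uniformly over grid values $\ell,\ell'\in[L/3,t-s]$. These vectors are thus within $o(1)$ of each other. By (\ref{eq:forward}),
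\begin{equation}\label{eq:center}
|\bar p|^2\leq q+o(1),\qquad Px_u=\bar p+o(1)\quad\text{uniformly for }u\in[t-L/2,t].
\end{equation}

\noindent\textbf{The operator for the old memory.}
Set $\tilde x_u=P_{\fl u}x_{\fl u}$. By (\ref{eq:rep}), $|\tilde x_u-x_u|=O(N^{-1/10})$. Define linear maps on $V$ by
\[\cU\iota(a,b,f)=\int f(u)\Phi(\tilde x_u)\d u,\qquad
\cT=\d\Phi(\bar p)^\top\cU,\qquad\text{so that}\quad\cT\iota(a,b,f)=\int f(u)\xi''(\bar p\cdot\tilde x_u)\tilde x_u\d u.\]
By (\ref{eq:isometry}), $\|\cU\|\leq1+o(1)$. The map $\cT$ sends $V_{u+\gamma}$ into $V_u$ and vanishes on $V_0$, so it is nilpotent and $\cT v=0$. Also
\[|\d\Phi(\bar p)w|^2=\xi''(|\bar p|^2)|w|^2+\xi'''(|\bar p|^2)(\bar p\cdot w)^2.\]
Let $e=\bar p/|\bar p|$, with $e=0$ if $\bar p=0$. Then $\|(I-ee^\top)\cT\|\leq\sqrt{\xi''(q)}+o(1)$ and $\|\cT\|\leq C_0$. Since $\Lambda(q)<1$, Lemma \ref{lem:nilpotent} shows that $(I-\chi\cT)^{-1}$ is bounded on $V$, uniformly in large $N$.

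\medskip
\noindent\textbf{Projection of the cavity field.}
Lemma \ref{lem:gram} and (\ref{eq:isometry}) give $a\cdot\eta_u=\langle\cU a,\Phi(x_u)\rangle+o(|a|)$ for $a\in V$. The vectors $\tilde x$ entering $\cU a$ lie in $V$, so $x_u$ may be replaced here by $Px_u$. Thus
\[P\eta_u=h+o(1)\quad\text{for }u\in[t-L/2,t],\qquad h:=\cU^\top\Phi(\bar p).\]
The same estimates and (\ref{eq:bessel}) give $P\int_s^tg(u)\dot W_u\d u=o(\|g\|)$. Now split (\ref{eq:rep}) as
\begin{equation}\label{eq:split}
x_u=y_u+\int_s^uG(u,u')\zeta_{u'}\d u'+o(1),\qquad y_u=G(u,0)x_0+m_uv+\int_0^sG(u,u')\zeta_{u'}\d u'\in V.
\end{equation}
Apply $P$, and use that $r$ is integrable with integral $\chi$. We obtain $y_u=y+o(1)$ uniformly for $u\in[t-L/4,t]$, where $y=\bar p-\chi h$.

\medskip
\noindent\textbf{Projection of the dynamics.}
For such $u$, Lemma \ref{lem:response} and (\ref{eq:center}) give
\begin{align*}
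\int_0^s\Sigma(u,u')x_{u'}\d u'&=\d\Phi(Px_u)^\top\cU y_u+o(1)=\cT y+o(1),\\
P\int_s^u\Sigma(u,u')x_{u'}\d u'&=\hat{\bar k}(0)\,\bar p+o(1).
\end{align*}
Integrate (\ref{eq:cavity}) over $[t-1,t]$ and apply $P$. The left side and the Brownian term are $o(1)$. As $\mu-\hat{\bar k}(0)=1/\chi$, what remains is
\[y/\chi=\cT y+F'(m)v+o(1).\]
Since $\cT v=0$, the resolvent bound implies $y=\chi F'(m)v+o(1)$. But $y_t\cdot v=m+o(1)$, so $m=\chi F'(m)$ and $y=mv+o(1)$.

Finally, take the inner product of (\ref{eq:split}) at $u=t$ and at $u=t-L/4$, using (\ref{eq:isometry}). The left side tends to $q$. On the right side the Brownian contribution vanishes, and the rest tends to $m^2+\chi^2\xi'(q)$.
\end{proof}

Under Assumption \ref{ass:root}, the condition $\Lambda(q)<1$ implies $q>0$, and therefore
\begin{equation}\label{eq:nozero}
(1-q)^2\xi'(q)\leq q\Lambda(q)<q.
\end{equation}
So in this case (\ref{eq:RS}) has no solution with $m=0$ and $\Lambda(q)<1$.

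\section{Growth of the overlap}\label{sec:growth}

Let $Y=X-b$. On $\cE_N(M)$, Lemma \ref{lem:overlap} and the bound $\|k(t,\cdot)\|\leq C_0$ give
\begin{equation}\label{eq:Y}
Y_t'=(\lambda_t-\mu_t)Y_t+\int_0^tk(t,s)Y_s\d s+\rho_t,\qquad|\rho_t|\leq C_M(1+t)^3+N^{-1/10}Y_t^*.
\end{equation}
We denote by $\cG$ the fundamental solution for $(\lambda_t-\mu_t,k)$.

\subsection{A comparison lemma}

\begin{lemma}\label{lem:compare}
Let $S$ be the fundamental solution for $(\alpha,k)$ on an interval $[0,\sigma]$, where $|\alpha_t|\leq C_0$ and $\|k(t,\cdot)\|\leq C_0$. Let $\mathcal B$ be a set of measure at most $C_M$.
\begin{enumerate}[(a)]
\item If $\kappa>0$ and $\alpha_t+\int_0^t|k(t,s)|e^{-\kappa(t-s)}\d s\leq\kappa$ for $t\notin\mathcal B$, then $|S(t,s)|\leq C_Me^{\kappa(t-s)}$.
\item If $k\geq0$, then $S>0$ and $S(t,s)\geq S(t,u)S(u,s)$ for $s\leq u\leq t$. Suppose also that, for fixed $\kappa\in\R$ and $\ell>0$, we have $\alpha_t+\int_{t-\ell}^tk(t,s)e^{-\kappa(t-s)}\d s\geq\kappa$ for all $t\geq\ell$ outside $\mathcal B$. Then $S(t,s)\geq c_Me^{\kappa(t-s)}$.
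\end{enumerate}
The constants may depend on $\kappa$ and $\ell$, but not on $\sigma$.
\end{lemma}
\begin{proof}
After multiplication by $\exp(-\int\alpha)$, the equation becomes a Volterra integral equation. Its Neumann series shows that a comparison principle holds when $k\geq0$, and that $|S|$ is at most the fundamental solution for $(\alpha,|k|)$. Let $C_1$ be a large constant, and write $|\cdot|$ also for Lebesgue measure.

In (a), the function $\exp(\kappa(t-s)+C_1|\mathcal B\cap[s,t]|)$ is a supersolution. In (b), discarding the memory of $[s,u]$ after time $u$ gives the product inequality. The function $\exp(\kappa(t-s)-C_1|(\mathcal B\cup[s,s+\ell])\cap[s,t]|)$ is a subsolution, which gives the lower bound.
\end{proof}

\subsection{Below the threshold}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
We may assume $\delta<1/4$. Set $\kappa=\delta/(2K)$, and let $\sigma$ be the first time that $|m_t|\geq N^{-1/4}$, capped at $T$. Along a convergent quiet sequence with $t_N\leq\sigma$, we have $\lambda_{t_N}\to\lambda$ and $q\geq q_*$. The bound $\|k(t,\cdot)\|\leq C_0$ controls large lags in the following integral, so (\ref{eq:laplace}) gives
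\begin{equation}\label{eq:symbol}
\lambda_{t_N}-\mu_{t_N}+\int_0^{t_N}|k(t_N,s)|e^{-\kappa(t_N-s)}\d s-\kappa\;\longrightarrow\;\lambda-\frac1{\hat r(\kappa)}.
\end{equation}
The limit is negative, because $\hat r(\kappa)<1-q\leq1-q_*$. Lemmas \ref{lem:exceptional} and \ref{lem:compare}(a) yield $|\cG(t,s)|\leq C_Me^{\kappa(t-s)}$ on $[0,\sigma]$. By (\ref{eq:Y}), the quantity $Q=\sup_{t\leq\sigma}e^{-\kappa t}|Y_t|$ satisfies $Q\leq C_M+C_MTN^{-1/10}Q$. Hence $X_\sigma^*\leq C_MN^{\delta/2}$, and $\sigma=T$ for large $N$. Letting $M\to\infty$ completes the proof.
\end{proof}

\subsection{Above the threshold}

\begin{proof}[Proof of Theorem \ref{thm:success}(a)]
Apply Propositions \ref{prop:limit} and \ref{prop:dichotomy} to the model with the same $\xi$ and with $F=0$. By (\ref{eq:nozero}), every limit has $q=q_*$. Then (\ref{eq:laplace}) identifies $\mu$, so the limit response is $r_*$, and it has the stated properties.

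Next suppose that $m_j\in\cM$ and $m_j\to0$. Since $\lambda(1-q_*)>1$, for large $j$ these points solve (\ref{eq:RS}) with some $q_j$. The first equation gives $q_j\to q=1-1/\lambda>q_*$. The second then gives $q=(1-q)^2\xi'(q)$, contradicting (\ref{eq:nozero}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:success}(b)]
Take $K=2/\kappa_*$, and fix $\kappa_*/2<\kappa_-<\kappa_*<\kappa_+$. Let $\sigma$ be defined as follows: $\sigma$ is the minimum of $T$, $\tau$, and the first time $t$ at which, for some $s\leq t$,
\begin{equation}\label{eq:stop}
G(t,s)\leq0,\qquad\text{or}\quad C(t,s)\leq0,\qquad\text{or}\quad m_tm_s\leq-N^{-1/4}.
\end{equation}
On $[0,\sigma]$ we have $k\geq0$. We will show that $\sigma=\tau$ with high probability.

\medskip
\noindent\textbf{Step 1: Quiet times are marginal.}
Consider a convergent quiet sequence with $t_N\leq\sigma$, and suppose that $m\neq0$. Then $m_s/m\geq-O(N^{-1/4})$ for all $s\leq t_N$. Divide (\ref{eq:Y}) by $\sqrt N\,m$ and integrate over $[t_N-1,t_N]$. Since $k\geq0$, Fatou's lemma gives
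\[0\geq F'(m)/m-\mu+\hat{\bar k}(0)=F'(m)/m-1/\chi.\]
If $q=q_*$, this says that $m\in\cM$. If $q>q_*$, then $m\in\cM$ by Proposition \ref{prop:dichotomy}. Both contradict $m\in[m_-,m_+]$. Thus $m=0$, and Proposition \ref{prop:dichotomy} with (\ref{eq:nozero}) gives $q=q_*$ and $r=r_*$.

The limit in (\ref{eq:symbol}) is therefore negative at $\kappa_+$. It is positive at $\kappa_-$, and remains so if the integral is truncated at a large fixed lag. Lemmas \ref{lem:exceptional} and \ref{lem:compare} give
\begin{equation}\label{eq:twosided}
c_Me^{\kappa_-(t-s)}\leq\cG(t,s)\leq C_Me^{\kappa_+(t-s)},\qquad s\leq t\leq\sigma.
\end{equation}
Set $U_t=Y_t/\cG(t,0)$. The product inequality gives $Y_s^*\leq C_MU_s^*\cG(s,0)$ and $|U_t|\leq|X_0|+\int_0^t|\rho_s|/\cG(s,0)\,\d s$. With (\ref{eq:Y}), these imply
\begin{equation}\label{eq:Ubound}
U_\sigma^*\leq C_M,\qquad\frac{|\rho_t|}{\cG(t,0)}\leq C_M\big(e^{-\kappa_-t/2}+N^{-1/10}\big)\quad\text{for }t\leq\sigma.
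\end{equation}

\medskip
\noindent\textbf{Step 2: The kernels stay positive.}
Let $\cG_0$ be the fundamental solution for $(-\mu,k)$, and let $\kappa_0=1/(100K)$. Since $\Lambda(q_*)=1$ and $\bar k\geq\xi''(0)r_*$, Proposition \ref{prop:limit} shows that $\int_0^\infty\bar k(t)e^{\kappa_0t}\d t=\infty$. Lemmas \ref{lem:exceptional} and \ref{lem:compare}(b), with $\kappa=-\kappa_0$ and large $\ell$, then give $\cG_0\geq c_MN^{-1/100}$ on $[0,\sigma]$. By (\ref{eq:G}) and the product inequality,
\[|G(t,s)-\cG_0(t,s)|\leq N^{-1/10}\cG_0(t,s)\int_s^t\frac{\d u}{\cG_0(u,s)}=o(1)\,\cG_0(t,s).\]
So $G\geq c_MN^{-1/100}$ on $[0,\sigma]$. Both integrals in (\ref{eq:C}) are nonnegative there, and hence
\[C(t,s)\geq c_MN^{-1/50}-N^{-1/4}-N^{-1/10}>0.\]
Thus neither of the first two conditions in (\ref{eq:stop}) holds at time $\sigma$. Since $|X_t|\leq C_Me^{\kappa_+t}$ on $[0,\sigma]$, it also follows that $\sigma\to\infty$ uniformly on $\cE_N(M)$.

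\medskip
\noindent\textbf{Step 3: The amplitude $U$ stabilizes.}
Along a quiet sequence with $t_N\leq\sigma$, consider $\cG(t_N+u,0)/\cG(t_N,0)$ and $Y_{t_N+u}/\cG(t_N,0)$ as functions of $u\leq0$. They are locally equicontinuous and bounded by $C_Me^{\kappa_-u}$. By (\ref{eq:Ubound}), any subsequential limits $g$ and $f$ satisfy $|f|\leq C_Mg$, and both solve
\[f'(u)=(\lambda-\mu)f(u)+\int_0^\infty\bar k(a)f(u-a)\d a.\]
Variation of constants from time $-\infty$ turns this into $f(u)=\lambda\int_0^\infty r_*(a)f(u-a)\d a$.

The Lau--Rao theorem \cite{laurao} states that every nonnegative continuous solution of such an equation on a half-line, with a positive kernel, is a multiple of $e^{\kappa u}$, where $\lambda\hat r_*(\kappa)=1$. We apply it to $g$ and to $f+C_Mg$. As $g(0)=1$, the ratio $f/g$ is constant. So $U_{t_N+u}-U_{t_N}\to0$ locally uniformly in $u\leq0$.

Fix $\delta,\ell>0$. By Lemma \ref{lem:exceptional}, there is a constant $L$ such that, for large $N$, some $t_1\in[\ell,L]$ satisfies $|U_u-U_{t_1}|\leq\delta$ on $[t_1-\ell,t_1]$. The function $Y_t-(U_{t_1}-\delta)\cG(t,0)$ solves the equation in (\ref{eq:Y}) with the same forcing $\rho$, and it is nonnegative on this interval. Use variation of constants from $t_1$, the product inequality, and (\ref{eq:twosided}--\ref{eq:Ubound}). For $t\in[t_1,\sigma]$ this gives
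\begin{align*}
U_t-U_{t_1}+\delta&\geq-\int_{t_1}^t\Big[C_M\int_0^{t_1-\ell}k(s,u)e^{-\kappa_-(s-u)}\d u+\frac{|\rho_s|}{\cG(s,0)}\Big]\d s\\
&\geq-C_Me^{-\kappa_-\ell/2}-o(1),
\end{align*}
where $C_M$ does not depend on $\ell$. The same bound holds for $-U$. Choosing $\ell$ large, we conclude that for every sufficiently large fixed $L$ and all large $N$,
\begin{equation}\label{eq:stable}
|U_t-U_L|\leq4\delta\quad\text{for all }t\in[L,\sigma].
\end{equation}

\medskip
\noindent\textbf{Step 4: Completing the proof.}
Take $L$ also so large that $|b_L|\leq\delta\cG(L,0)$ on $\cE_N(M)$. By Lemma \ref{lem:gaussian}, $|X_L|>6\delta\cG(L,0)$ outside an event of probability at most $6\delta+o(1)$. In that case $|U_L|>5\delta$. By (\ref{eq:stable}), throughout $[L,\sigma]$ the amplitude $U_t$ has the sign of $X_L$ and satisfies $|U_t|\geq\delta$.

Any value of $X$ on $[0,\sigma]$ with the opposite sign is therefore $O(T^2)$. So the last condition in (\ref{eq:stop}) does not hold at $\sigma$ either. Furthermore,
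\[c_M\delta e^{\kappa_-\sigma}-M(1+T)^2\leq|X_\sigma|\leq\sqrt N,\]
so $\sigma\leq(\log N)/(2\kappa_-)+O(1)<T$. Hence $\sigma=\tau$. The bound $|X_\tau|\leq C_Me^{\kappa_+\tau}$ then gives $\tau\geq(\log N)/(2\kappa_+)-O(1)$. The sign of $m_\tau$ is that of $X_L$, which is positive with probability tending to $1/2$ by Lemma \ref{lem:gaussian}. We conclude by letting $\delta\to0$, $M\to\infty$ and $\kappa_\pm\to\kappa_*$.
\end{proof}

\appendix

\section{The signal coordinate at bounded times}

\begin{lemma}\label{lem:gaussian}
For fixed $L,\delta>0$, we have $\limsup_N\P[|X_L|\leq\delta\cG(L,0)]\leq\delta$ and $\P[X_L>0]\to1/2$.
\end{lemma}
\begin{proof}
We work on $[0,L]$, first under the law $\P_0$ of the model with $F=0$. The pair $(C,\mu)$ is tight in the uniform topology by Kolmogorov's criterion, and we pass to a convergent subsequence. By (\ref{eq:G}) and Gronwall's lemma, $G$ and $k$ converge jointly with this pair to functions of its limit.

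By rotational invariance of $\P_0$, we may take $v=g/|g|$ for an independent standard Gaussian vector $g$. Given everything but $g$, the processes
\[X_t,\qquad\Xi_t=\sqrt N\int_0^tv\cdot\eta_s\d s,\qquad w_t=\sqrt N\,v\cdot W_t\]
are jointly Gaussian up to a common factor $1+o_\P(1)$. Their covariances are the inner products of the corresponding vectors. So they converge jointly with the kernels, along a further subsequence. Condition on the limiting kernels. By Lemma \ref{lem:gram}, the limits $X_0,\Xi,w$ are independent and centered Gaussian, $X_0$ is standard normal, and $w$ is a standard Brownian motion. By (\ref{eq:cavity}),
\begin{equation}\label{eq:limitX}
\d X_t=\Big[-\mu_tX_t+\int_0^tk(t,s)X_s\d s\Big]\d t+\d\Xi_t+\sqrt2\,\d w_t.
\end{equation}

For the law of $(J,\{x_t\}_{t\leq L})$, Girsanov's theorem gives
\[\log\frac{\d\P}{\d\P_0}=\frac1{\sqrt2}\int_0^L\lambda_tX_t\d w_t-\frac14\int_0^L\lambda_t^2X_t^2(1-m_t^2)\d t.\]
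The martingales $w$ have quadratic variation at most $L$, so the stochastic integrals converge jointly with their integrands \cite{kurtzprotter}. The limiting likelihood ratio is the Girsanov density that adds $\lambda X_t$ to the drift in (\ref{eq:limitX}). Since this equation is linear, the density has mean one given the kernels, $X_0$ and $\Xi$.

By Le Cam's third lemma, under $\P$ the limit of $X$ solves (\ref{eq:limitX}) with this added drift, and with the same conditional independence of its inputs. The spike changes $\mu_t$ by $m_tF'(m_t)=o_\P(1)$. Hence, again by (\ref{eq:G}), $\cG$ converges jointly to the fundamental solution of the new equation. Given the kernels, the limit of $X_L$ is thus $\cG(L,0)X_0$ plus an independent centered Gaussian variable of positive variance. Both claims follow.
\end{proof}

\end{document}
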